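\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{sideremark}[equation]{Side-remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ann}{ann}

\begin{document}
\title{Rational points on linear sections of flag varieties\\ and the canonical dimension of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}
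\maketitle

\begin{abstract}
Let $G$ be the split group of type $E_8$ over an arbitrary field.
Its canonical dimension is known to be at least 60, and multiplicity-free products of Schubert divisors give the upper bound 86.
We prove that it is at most 63.
The main step is to show that every linear section of codimension 11 of the split adjoint variety of $G$ in characteristic zero has a rational point, although the largest linear spaces on this variety have dimension 7.

On the way, we find that the canonical dimension of the split simply connected group of type $E_7$ equals 17.
The same method shows that the canonical dimension of the split adjoint group of type $E_6$ is 16 or 17.
\end{abstract}

\section{Introduction}
Let $G$ be a split semisimple algebraic group, and let $\cE$ be a $G$-torsor over a field $F$.
An extension $K$ of $F$ \emph{splits} $\cE$ if $\cE(K)\ne\varnothing$.
The \emph{canonical dimension} $\cd(\cE)$ is the smallest integer $d$ such that every extension of $F$ splitting $\cE$ contains a subextension of transcendence degree at most $d$ that still splits $\cE$.
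Equivalently, it is the smallest transcendence degree of a generic splitting field of $\cE$.
The maximum of $\cd(\cE)$ over all $G$-torsors over all extensions of the base field is denoted by $\cd(G)$.
This invariant was introduced in \cite{BR}. For the comparison of its definitions, see \cite{KM} and \cite[\S 4]{M}.

We are interested in the groups of type $E$, and first of all in $E_8$.
A lower bound for $\cd(G)$ is given by the canonical $p$-dimension $\cd_p(G)$, for any prime $p$.
These numbers do not depend on the base field and were computed in \cite{KM} and \cite{Z1}. In particular,
\begin{equation}\label{lowerbounds}
\cd_2(E_8)=60,\qquad \cd_2(E_7^{\mathrm{sc}})=17,\qquad \cd_3(E_6^{\mathrm{ad}})=16,
\end{equation}
where the superscripts stand for ``simply connected'' and ``adjoint''.
Upper bounds are harder to obtain, because they require rational points rather than zero-cycles of degree prime to $p$.
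Our result is the following.

\begin{theorem}\label{main}
Over an arbitrary field, the split groups satisfy
$$
60\le \cd(E_8)\le 63,\qquad \cd(E_7^{\mathrm{sc}})=17,\qquad 16\le\cd(E_6^{\mathrm{ad}})\le 17.
$$
\end{theorem}

Let us compare this with earlier estimates.
Karpenko \cite{K1} produced rational points by intersecting a subvariety of a flag variety with a Schubert variety, when the intersection number is 1.
For simply laced groups, Devyatov \cite{D1} determined the largest degree of a monomial in Schubert divisors to which this argument applies (a \emph{multiplicity-free} monomial).
He deduced that $\cd(E_7^{\mathrm{sc}})\le 37$ and $\cd(E_8)\le 86$, see \cite{D2}.
His computation also shows that multiplicity-free monomials cannot give better bounds.
The method was extended to other groups, including $E_6^{\mathrm{ad}}$, in \cite{Z2}; see also \cite{RZ}.

To explain where our additional rational points come from, consider the adjoint variety $X\subset\PP^{247}$ of type $E_8$. It has dimension 57.
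By \cite{D1}, the $c$th power of its hyperplane class is multiplicity-free only for $c\le 7$. Geometrically, this corresponds to intersecting $c$ hyperplanes with a fixed $\PP^7\subset X$.
We let this $\PP^7$ depend on the hyperplanes.
The fork of the Dynkin diagram gives a $\PP^6\subset X$ and a family of spaces $\PP^7\subset X$, one through each hyperplane of this $\PP^6$.
A suitable member of the family can be found by solving linear equations, and this works for $c\le 10$ (Proposition \ref{fork}).

The same argument for $E_7$, applied to eight special hyperplanes, shows that any two vectors of the 56-dimensional representation are annihilated by a rational root element (Theorem \ref{pairs}).
We use this fact twice.
First, it gives $\cd(E_7^{\mathrm{sc}})\le 17$.
Second, it allows us to choose the $\PP^6$ above in a special position, and to reach $c=11$ (Theorem \ref{eleven}).
The estimate for $E_8$ is then $(57-11)+17=63$.

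We do not determine the exact value of $\cd(E_8)$, nor that of $\cd(E_6^{\mathrm{ad}})$.
Side-remark \ref{gap} states what would be enough to close these two gaps.

\section{Notation and Preliminaries}
Unless stated otherwise, all fields have characteristic zero. The general case will follow from Lemma \ref{charzero}.

\subsection{Groups and representations}
Let $G$ be a split simply connected semisimple group over a field $K$, with a split maximal torus contained in a Borel subgroup $B$.
We write $\alpha_i$, $\varpi_i$, and $P_i\supseteq B$ for the simple root, the fundamental weight, and the maximal parabolic subgroup attached to a vertex $i$ of the Dynkin diagram.
Recall that $G(K)$ acts transitively on $(G/P_i)(K)$.

We use Bourbaki's numbering. So, the diagram $E_r$ is the chain $1,3,4,\ldots,r$ with the vertex 2 attached to the vertex 4.
We allow $4\le r\le 8$, where $E_4=A_4$ and $E_5=D_5$.
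For a set of vertices $I$, let $G_I$ be the subgroup generated by the root subgroups for $\pm\alpha_i$, $i\in I$.

Let $V$ be the irreducible representation with highest weight $\varpi_i$.
The orbit of the highest weight line is a closed subvariety $X\subseteq\PP(V)$ isomorphic to $G/P_i$.
Let $\widehat X\subseteq V$ be the cone over it, including 0.
By a \emph{linear section of codimension $c$} we mean the common zero locus on $X$ of any $c$ linear forms defined over $K$. No transversality is assumed.

A weight $\mu$ of $V$ is \emph{extremal} if it is in the Weyl group orbit of $\varpi_i$.
Its weight space is then spanned by one vector $v_\mu$, and $v_\mu\in\widehat X$.
If $\langle\mu,\alpha_j^\vee\rangle\ge0$ for all $j\in I$, then $v_\mu$ is a highest weight vector for $G_I$.
We denote the irreducible $G_I$-module that it generates by $V_I(\mu)$.

\begin{lemma}\label{path}
Let $\mu$ be an extremal weight, and let $I=\{i_1,\ldots,i_k\}$ be a simple path in a simply laced Dynkin diagram.
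Suppose that $\langle\mu,\alpha_{i_1}^\vee\rangle=1$ and $\langle\mu,\alpha_{i_j}^\vee\rangle=0$ for $j>1$.
Then the weights of $V_I(\mu)$ are
$$
\mu,\quad \mu-\alpha_{i_1},\quad\ldots,\quad \mu-\alpha_{i_1}-\ldots-\alpha_{i_k},
$$
and $V_I(\mu)\subseteq\widehat X$.
\end{lemma}
\begin{proof}
The module $V_I(\mu)$ is the standard representation of $G_I\cong SL_{k+1}$. All its nonzero vectors are in the orbit of $v_\mu$.
\end{proof}

We will need the following form of the Lang--Nishimura lemma.
\begin{lemma}\label{nishimura}
Let $S$ be a smooth integral variety over a field $K$ of any characteristic, and let $Z\to S$ be a proper morphism with a rational section.
Then $Z(K)\to S(K)$ is surjective.
\end{lemma}
\begin{proof}
A regular system of parameters at $s\in S(K)$ defines a valuation of $K(S)$ with center $s$ and residue field $K$.
Apply the valuative criterion of properness.
\end{proof}

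\subsection{Canonical dimension}
In this subsection, $G$ is split semisimple, but not necessarily simply connected.
The next two lemmas are standard. An induction of the kind used in the first one appears in \cite{K2} for spinor groups.

\begin{lemma}\label{levi}
Suppose that $\varpi_i$ is a character of the maximal torus of $G$.
Let $H$ be the derived group of the Levi subgroup $L$ of $P_i$.
Let $\cE$ be a $G$-torsor over $F$, and let $Z\subseteq\cE/P_i$ be a closed subscheme that has a point over every field splitting $\cE$.
Then $\cd(\cE)\le\dim Z+\cd(H)$.
\end{lemma}
\begin{proof}
The character $\varpi_i\colon L\to\Gm$ has the section $\alpha_i^\vee$, so its kernel is connected and equals $H$.

Let $K$ split $\cE$. A point of $Z(K)$ is defined over a subextension $K_1$ of transcendence degree at most $\dim Z$.
The fiber of $\cE\to\cE/P_i$ over this point is a $P_i$-torsor over $K_1$ that induces $\cE_{K_1}$.
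Since the unipotent radical of $P_i$ is split, this torsor comes from an $L$-torsor. By Hilbert's Theorem 90, it comes from an $H$-torsor $\cE'$.

Over $K$, the $P_i$-torsor is trivial, because $G(K)\to(G/P_i)(K)$ is surjective. Hence the $L$-torsor is trivial over $K$.
The map $L(K)\to\Gm(K)$ is also surjective, so $K$ splits $\cE'$.
Therefore, $K$ contains an extension of $K_1$ of transcendence degree at most $\cd(H)$ that splits $\cE'$. This extension splits $\cE$.
\end{proof}

\begin{lemma}\label{charzero}
If $\cd(\cE)\le d$ for all $G$-torsors over fields of characteristic zero, then the same holds over all fields.
\end{lemma}
\begin{proof}
First, let us check that $\cd(\cE)\le d$ if and only if there is a rational map from $\cE/B$ to a closed subvariety $Y\subseteq\cE/B$ of dimension at most $d$.
A field splits $\cE$ exactly when $\cE/B$ has a point over it.
If $\cd(\cE)\le d$, we get $Y$ by applying the definition to the function field of $\cE/B$.
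Conversely, given $Y$, Lemma \ref{nishimura} provides a point of $Y$ over each splitting field, and its residue field splits $\cE$.

Now let $\cE$ be a torsor over a field $F$ of positive characteristic.
Choose a complete discrete valuation ring of characteristic zero with residue field $F$.
The torsor lifts to a torsor $\tilde\cE$ under the Chevalley group over this ring \cite[Exp.~XXIV, Proposition 8.1]{SGA}.
The scheme $\tilde\cE/B$ is smooth and projective, with geometrically integral fibers.

Take $Y$ as above in the generic fiber, and let $\overline Y$ be its closure. The special fiber of $\overline Y$ has dimension at most $d$.
The local ring of $\tilde\cE/B$ at the generic point of the special fiber is a discrete valuation ring, so the rational map to $\overline Y$ is defined at this point.
Its restriction to $\cE/B$ is the required map.
\end{proof}

We will use the following two known estimates.
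\begin{lemma}[\cite{K2}, \cite{BR}]\label{small}
We have $\cd(\Spin_{12})\le 8$ and $\cd(SL_6/\mu_3)\le 2$.
\end{lemma}
\begin{proof}
A $\Spin_{12}$-torsor gives a 12-dimensional quadratic form in $I^3$, and it splits if and only if this form is hyperbolic.
Over a splitting field, every 7-dimensional subform is isotropic. So the form becomes isotropic over a subextension of transcendence degree at most 5.
By Pfister's theorem on 10-dimensional forms in $I^3$, it is then Witt equivalent to a scalar multiple of a 3-fold Pfister form.
A point on the 3-dimensional quadric of a neighbor of this Pfister form completes the splitting.

An $SL_6/\mu_3$-torsor gives a central simple algebra of degree 6 and exponent dividing 3, and it splits if and only if the algebra does.
The index of this algebra divides 3, so a point on a Severi--Brauer surface is enough.
\end{proof}

\section{A sufficient condition for a rational point}\label{sectionfork}
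In this section, $G$ is split simply connected of type $E_r$, $4\le r\le 8$, and $V$ has highest weight $\varpi_r$.
We start with a few subspaces of $V$. Set
$$
\lambda=\varpi_r-\alpha_r-\alpha_{r-1}-\ldots-\alpha_4=\varpi_2+\varpi_3-\varpi_4.
$$
This weight is extremal, and so are
$$
\lambda-\alpha_2=\varpi_3-\varpi_2,\qquad
\lambda-\alpha_3=\varpi_1+\varpi_2-\varpi_3,\qquad
\lambda-\alpha_3-\alpha_1=\varpi_2-\varpi_1.
$$
The two simple paths of the diagram that start at $r$ and end at 2 and at 1 give
$$
R=V_{\{r,\ldots,4,2\}}(\varpi_r),\qquad U=V_{\{r,\ldots,4,3,1\}}(\varpi_r).
$$
By Lemma \ref{path}, both subspaces are contained in $\widehat X$, and $\dim R=r-1$, $\dim U=r$.

If we remove the vertex 3, we get the subgroup $SL(R)\times SL(T)$, where $T$ is the standard representation of $G_{\{1\}}$.
Let $t_1$ and $t_2$ be highest and lowest weight vectors of $T$.
Let $M$ be the module generated by $v_{\lambda-\alpha_3}$ under this subgroup.
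The vertices $r$ and 2 are the two ends of the diagram of $SL(R)$, so the formula for $\lambda-\alpha_3$ shows that
$$
M\cong R^*\otimes T.
$$
We fix such an isomorphism.

Finally, let $J=V_{\{2,\ldots,r\}}(\varpi_r)$. This is the vector representation of a group of type $D_{r-1}$, so $\dim J=2r-2$.
It contains $R$ and $v_{\lambda-\alpha_3}$, and it is stable under $SL(R)$. Hence
\begin{equation}\label{jdecomposition}
J=R\oplus(R^*\otimes t_1),\qquad R\oplus M=J\oplus(R^*\otimes t_2).
\end{equation}

\begin{lemma}\label{family}
For each nonzero $y\in R^*$, the $r$-dimensional subspace
$$
U_y=\ker y\oplus(y\otimes T)\subseteq R\oplus M
$$
is contained in $\widehat X$.
\end{lemma}
\begin{proof}
Let $y_0$ be a highest weight vector of $R^*$.
Then $\ker y_0$ is spanned by the weight vectors of $R$ other than $v_{\lambda-\alpha_2}$.
Also, $y_0\otimes T$ is spanned by $v_{\lambda-\alpha_3}$ and $v_{\lambda-\alpha_3-\alpha_1}$.
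By Lemma \ref{path}, $U_{y_0}=U\subseteq\widehat X$.
The group $SL(R)$ is transitive on $R^*\setminus\{0\}$, and $gU_{y_0}=U_{gy_0}$ for $g\in SL(R)$.
\end{proof}

\begin{proposition}\label{fork}
Let $A\subseteq V^*$ be a subspace of dimension $c$, defined over $K$.
Suppose that one of the following conditions holds.
\begin{enumerate}
\item\label{forkzero} $2c\le 3r-4$.
\item\label{forkone} $2c\le 3r-3$, and a nonzero element of $A$ vanishes on $gJ$ for some $g\in G(K)$.
\item\label{forktwo} $2c\le 3r-2$, and a nonzero element of $A$ vanishes on $g(R\oplus M)$ for some $g\in G(K)$.
\end{enumerate}
Then the elements of $A$ have a common zero in $X(K)$.
\end{proposition}
\begin{proof}
After replacing $A$ with a translate, we may assume that $g=1$.
If the restriction $A\to R^*$ is not surjective, there is a common zero in $\PP(R)\subseteq X$, and we are done.
So suppose that it is surjective, and let $A'$ be its kernel. Then $\dim A'=c-r+1$.

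Let us look for a nonzero $y\in R^*$ such that $A'$ vanishes on $y\otimes T$.
Each element $f$ of a basis of $A'$ gives two linear equations on $y$:
$$
f(y\otimes t_1)=0,\qquad f(y\otimes t_2)=0.
$$
In cases \ref{forkone} and \ref{forktwo}, the special element of $A$ belongs to $A'$, and we include it in the basis.
By (\ref{jdecomposition}), one of its equations is trivial in case \ref{forkone}, and both are trivial in case \ref{forktwo}.
So in all three cases, at most $r-2$ equations remain. Since $\dim R^*=r-1$, a nonzero solution $y$ exists over $K$.

Now $A'$ vanishes on $U_y$. Therefore, the image of $A$ in $U_y^*$ has dimension at most $\dim(A/A')=r-1$.
Since $\dim U_y=r$, there is a common zero in $\PP(U_y)(K)$. It belongs to $X$ by Lemma \ref{family}.
\end{proof}

\begin{example}
For $r=4$, the variety $X$ is the Grassmannian of planes in $K^5$, and condition \ref{forkzero} reads $c\le 4$.
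The smooth sections of codimension 4 are del Pezzo surfaces of degree 5.
So in this case we recover the rational point whose existence is known from the theorem of Enriques and Swinnerton-Dyer.
\end{example}

For $r=7$, condition \ref{forkzero} gives the following.
\begin{corollary}\label{eight}
Every linear section of codimension 8 of the split variety $E_7/P_7\subset\PP^{55}$ has a rational point.\qed
\end{corollary}

\section{Pairs of vectors in type $E_7$}
In this section, $r=7$ and $\fg$ is the Lie algebra of $G$.
The 56-dimensional module $V$ has an invariant symplectic form $\langle\cdot,\cdot\rangle$, which we use to identify $V^*$ with $V$.
Let $e_\theta\in\fg$ be a root vector for the highest root $\theta=\varpi_1$.
A \emph{root element} is an element of $\fg$ conjugate to $e_\theta$ over an algebraic closure.
The lines spanned by root elements form the variety $G/P_1\subset\PP(\fg)$.
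Our goal is the following theorem.

\begin{theorem}\label{pairs}
For any two vectors $v,v'\in V$ defined over $K$, there is a root element $z\in\fg$ defined over $K$ such that $zv=zv'=0$.
In particular, any two linear forms on $V$ vanish simultaneously on $gJ$ for some $g\in G(K)$.
\end{theorem}

\subsection{The stabilizer of a general pair}
Let $\fh$ be the Lie algebra of $G_{\{2,3,4,5\}}\cong\Spin_8$, and let $O_1,O_2,O_3$ be its 8-dimensional representations.
The centralizer of $\fh$ in $\fg$ is $\fsl(T_1)\oplus\fsl(T_2)\oplus\fsl(T_3)$, where $\dim T_i=2$.
We use the well-known triality decompositions (see, for example, \cite{LM}):
$$
\fg=\fh\oplus\bigoplus_{i=1}^3\fsl(T_i)\oplus\bigoplus_{i=1}^3\fm_i,
\qquad
V=C\oplus\bigoplus_{i=1}^3 O_i\otimes T_i.
$$
Here $C=T_1\otimes T_2\otimes T_3$, and $\fm_i=O_i\otimes T_j\otimes T_k$ for $\{i,j,k\}=\{1,2,3\}$.
The four summands of $V$ are orthogonal to each other, and $C$ is the subspace annihilated by $\fh$.

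By equivariance, the action of $\fm_i$ gives maps
\begin{equation}\label{actions}
\fm_i\otimes C\to O_i\otimes T_i,\qquad
\fm_i\otimes(O_j\otimes T_j)\to O_k\otimes T_k.
\end{equation}
The first one is a multiple of the contraction of the factors $T_j$ and $T_k$.
The second one is a multiple of the contraction of the factors $T_j$, combined with the triality product $O_i\otimes O_j\to O_k$.
Both multiples are nonzero. Indeed, $V$ is minuscule, so a root vector $e_\alpha$ acts nontrivially on $v_\mu$ whenever $\mu+\alpha$ is a weight.

The normalizer of $\fh$ in $G$ permutes the three algebras $\fsl(T_i)$ transitively.
To see this, note that the Weyl groups of the two subdiagrams of type $D_5$ containing $\{2,3,4,5\}$ induce two different transpositions of $O_1,O_2,O_3$.

The description of the stabilizer in the next lemma is classical, see \cite{E}. We include a proof, since we also need the last statement.

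\begin{lemma}\label{generic}
Let $(v,v')$ be the generic point of $V\oplus V$, and let $K'=K(V\oplus V)$.
Then the stabilizer of $(v,v')$ in $\fg_{K'}$ is conjugate to $\fh$ over an algebraic closure of $K'$.
None of the three simple ideals of its centralizer is defined over $K'$.
\end{lemma}
\begin{proof}
Let $C^\circ\subseteq C\oplus C$ be the open set of pairs with the following two properties.
\begin{enumerate}
\item The stabilizer of the pair in $\bigoplus\fsl(T_i)$ is zero.
\item For each $i$, contraction with the pair is an isomorphism $T_j\otimes T_k\to T_i\oplus T_i$.
\end{enumerate}
Let us check that $C^\circ\ne\varnothing$.
The second property holds generically because, for a fixed $i$, every linear map $T_j\otimes T_k\to T_i\oplus T_i$ comes from a pair.
The first one holds for the pair $e_{111}+e_{222}$, $e_{211}+e_{121}+e_{112}$, written in a tensor basis of $C$.
Indeed, the stabilizer of the first vector consists of the triples $\mathrm{diag}(a_i,-a_i)$ with $a_1+a_2+a_3=0$, and such a triple annihilates the second vector only if all $a_i$ vanish.

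At a point of $C^\circ$, the action maps $\fm_i$ isomorphically onto $(O_i\otimes T_i)^{\oplus2}$, by (\ref{actions}).
So the stabilizer of this point in $\fg$ is $\fh$, and the differential of the map $G\times C^\circ\to V\oplus V$ is surjective.
The image $\Omega$ of this map is therefore open and dense. This proves the first statement.

Let $\Omega'\to\Omega$ be the covering of degree 3 whose points are pairs of vectors together with a simple ideal in the centralizer of their stabilizer.
Consider the map $G\times C^\circ\to\Omega'$ given by $(g,u)\mapsto(gu,g\,\fsl(T_1))$.
It is surjective, because the normalizer of $\fh$ preserves $C^\circ$ and is transitive on the three ideals.
So $\Omega'$ is irreducible, and the covering has no rational section.
\end{proof}

\subsection{Root elements of the stabilizer}
We recall some facts on triality, see \cite[Chapters III and IV]{C}.
For a nonzero isotropic vector $a$ of $O_2$ or of $O_3$, set $\ann(a)=\{b\in O_1\mid a\cdot b=0\}$.
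\begin{enumerate}
\item[(a)] The subspace $\ann(a)$ is totally isotropic of dimension 4.
If $a\in O_2$ and $a'\in O_3$ are nonzero isotropic vectors with $a\cdot a'=0$, then $\dim(\ann(a)\cap\ann(a'))=3$.
\item[(b)] The map $z\mapsto zO_1$ is a bijection between the root elements of $\fh$, up to scalars, and the totally isotropic planes in $O_1$.
Under the isomorphism $\fh\cong\Lambda^2O_1$, the element $z$ spans $\Lambda^2(zO_1)$.
\item[(c)] For a root element $z\in\fh$ and a nonzero isotropic vector $a\in O_j$, $j\in\{2,3\}$, we have $a\in zO_j$ if and only if $zO_1\subseteq\ann(a)$.
\end{enumerate}
These facts remain true after any permutation of the indices.

\begin{lemma}\label{linearfamily}
Suppose that the base field is algebraically closed.
Let $x=x_1+x_2+x_3\in\widehat X$, where $x_i\in O_i\otimes T_i$, and suppose that at least two of the vectors $x_i$ are nonzero.
Then
$$
\Phi(x)=\{[z]\in\PP(\fh)\mid z\text{ is a root element and }x\in zV\}
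$$
is a nonempty linear subspace of $\PP(\fh)$.
\end{lemma}
\begin{proof}
We have $\langle\xi x,x\rangle=0$ for all $\xi\in\fg$.
It suffices to check this for $x=v_{\varpi_7}$, and then it holds because $2\varpi_7$ is not a root.

Let $I_i\subseteq O_i$ be the smallest subspace such that $x_i\in I_i\otimes T_i$. Then $\dim I_i\le2$.
The form on $O_i\otimes T_i$ is the tensor product of the symmetric form on $O_i$ and the symplectic form on $T_i$.
So the equations for $\xi\in\fsl(T_i)$ say that $I_i$ is totally isotropic.
For $\xi\in\fm_i$, we have $\xi x_i\in C$, and hence $\langle\xi x,x\rangle=2\langle\xi x_j,x_k\rangle$.
By (\ref{actions}), these equations say that $I_j\cdot I_k=0$.

Renumber the summands so that $\dim I_1$ is maximal.
Let $D\subseteq O_1$ be the intersection of the subspaces $\ann(a)$ for all nonzero $a\in I_2$ and all nonzero $a\in I_3$.
There is at least one such $a$, so $D$ is totally isotropic. Also, $I_1\subseteq D$.

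For $z\in\fh$, we have $zV=\bigoplus zO_i\otimes T_i$.
So by (b) and (c), the points of $\Phi(x)$ correspond to the planes $\Pi$ such that $I_1\subseteq\Pi\subseteq D$.
If $\dim I_1=2$, there is exactly one such plane.
If $\dim I_1=1$, then $\dim D\in\{3,4\}$ by (a), and $\Phi(x)=\PP(I_1\wedge D)\subseteq\PP(\Lambda^2O_1)$.
\end{proof}

\begin{proof}[Last steps of the proof of Theorem \ref{pairs}]
The variety of triples $(v,v',[z])$ with $zv=zv'=0$ is closed in $(V\oplus V)\times G/P_1$, so it is proper over $V\oplus V$.
By Lemma \ref{nishimura}, it suffices to find $z$ for the generic pair, over the field $K'=K(V\oplus V)$.

Let $\fh'\subseteq\fg_{K'}$ be the stabilizer of the generic pair, and let $C'\subseteq V_{K'}$ be the subspace annihilated by $\fh'$.
By Lemma \ref{generic}, $\dim C'=8$.
By Corollary \ref{eight}, there is a nonzero vector $x\in\widehat X(K')$ orthogonal to $C'$.

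Over an algebraic closure of $K'$, let us identify $\fh'$ with $\fh$ by conjugation.
Then $x=x_1+x_2+x_3$ with $x_i\in O_i\otimes T_i$.
Assume that only one $x_i$ is nonzero. Then $\fsl(T_i)$ is the only simple ideal of the centralizer that does not annihilate $x$.
So this ideal is defined over $K'$, a contradiction with Lemma \ref{generic}.

Therefore, Lemma \ref{linearfamily} applies, and $\Phi(x)$ is a nonempty linear subspace of $\PP(\fh')$.
Its definition involves only $x$ and $\fh'$, so it is Galois invariant. Hence it has a $K'$-point $[z]$.
Since $z\in\fh'$, we have $zv=zv'=0$. This proves the first statement.

For the second statement, write $[z]=g[e_\theta]$ with $g\in G(K)$.
The subspace $e_\theta V$ is spanned by the 12 weight vectors $v_\mu$ with $\langle\mu,\theta^\vee\rangle=1$, so it equals $J$.
Thus $gJ=zV$, and $zV$ is orthogonal to every vector annihilated by $z$.
\end{proof}

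\section{Linear sections in types $E_8$ and $E_6$}
In this section, we will arrange conditions \ref{forkone} and \ref{forktwo} of Proposition \ref{fork}.
Apart from Theorem \ref{pairs}, we only need the fact that an alternating form on a space of odd dimension is degenerate.

Let $S$ be a half-spin representation of the split group $\Spin_{2n}$.
Let $i$ be the vertex of the diagram $D_n$ corresponding to its highest weight, and let $j$ be the vertex corresponding to the other half-spin representation.
Removing $j$ (resp.\ $i$) gives a subgroup $\Gamma_1\cong SL_n$ (resp.\ $\Gamma_2\cong SL_n$).
Let $N\subseteq S$ be the $\Gamma_1$-module generated by a highest weight vector.

\begin{lemma}\label{kernel}
If $n\ge3$ is odd, then every linear form $f$ on $S$ vanishes on $gN$ for some $g\in\Spin_{2n}(K)$.
\end{lemma}
\begin{proof}
As a $\Gamma_2$-module, $S$ is the even part of the exterior algebra of $K^n$, and 1 is a highest weight vector.
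The list of weights in Lemma \ref{path} shows that
$$
N=K\cdot1\oplus(e_1\wedge K^n).
$$
The form $f$ vanishes on some nonzero vector of $N$, and $\Gamma_1(K)$ is transitive on $N\setminus\{0\}$.
So we may assume that $f(1)=0$.

The restriction of $f$ to $\Lambda^2K^n$ is an alternating form on $K^n$. It has a nonzero radical, since $n$ is odd.
The group $\Gamma_2(K)$ fixes 1 and moves any nonzero vector of the radical to $e_1$.
After this, $f$ vanishes on $N$.
\end{proof}

\begin{theorem}\label{eleven}
Every linear section of codimension 11 of the split variety $E_8/P_8\subset\PP^{247}$ has a rational point.
\end{theorem}
\begin{proof}
We use the notation of Section \ref{sectionfork} with $r=8$.
We may assume that the linear forms span a subspace $A\subseteq V^*$ of dimension exactly 11.
Since $2\cdot11=3\cdot8-2$, it suffices to find an element of $A$ as in condition \ref{forktwo} of Proposition \ref{fork}.

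\emph{First}, let us find a nonzero $f\in A$ that vanishes on a translate of $J$.
Set $x=v_{\varpi_8}$ and $\mu=\varpi_8-\alpha_8=\varpi_7-\varpi_8$.
The group $G'=G_{\{1,\ldots,7\}}$ has type $E_7$ and fixes $x$, and $V'=V_{\{1,\ldots,7\}}(\mu)$ is its 56-dimensional representation.
The subspace $J'=V_{\{2,\ldots,7\}}(\mu)$ plays the role of $J$ for $V'$.
We have $Kx\oplus J'\subset J$, and these two spaces have dimensions 13 and 14.

Choose linearly independent $f_1,f_2\in A$ vanishing at $x$.
By Theorem \ref{pairs}, applied to their restrictions to $V'$, both forms vanish on $gJ'$ for some $g\in G'(K)$.
Since $gx=x$, they vanish on the hyperplane $g(Kx\oplus J')$ of $gJ$.
So a nonzero linear combination $f$ of $f_1$ and $f_2$ vanishes on $gJ$.
After replacing $A$ with a translate, we may assume that $f$ vanishes on $J$.

\emph{Second}, consider the group $G_{\{2,\ldots,8\}}\cong\Spin_{14}$. It preserves $J$.
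The vector of weight $\lambda-\alpha_3-\alpha_1=\varpi_2-\varpi_1$ generates its half-spin representation $S\subset V$.
In the notation of Lemma \ref{kernel}, we have $n=7$, $i=2$, and $j=3$. Hence $\Gamma_1=SL(R)$ and $N=R^*\otimes t_2$.
By this lemma, $f$ vanishes on $gN$ for some $g\in G_{\{2,\ldots,8\}}(K)$. It also vanishes on $gJ=J$.
By (\ref{jdecomposition}), it vanishes on $g(R\oplus M)$.
\end{proof}

For $E_6$, we will work inside a spinor tenfold.
The 6-dimensional quadrics in its hyperplane sections, which appear in the next proof, are well known; see \cite{Ku} for their geometry.

\begin{proposition}\label{six}
Every linear section of codimension 6 of the split spinor tenfold in $\PP^{15}$ has a rational point.
The same is true for the split variety $E_6/P_2\subset\PP^{77}$.
\end{proposition}
\begin{proof}
The spinor tenfold is the variety $X$ of Section \ref{sectionfork} for $r=5$.
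Since $2\cdot6=3\cdot5-3$, it suffices to show that every linear form $f$ on $V$ vanishes on a $G(K)$-translate of $J$.

Apply Lemma \ref{kernel} with $n=5$ and $S=V$. Here $N=U$, so we may assume that $f$ vanishes on $U$.
The group $G_{\{1,3,4,5\}}\cong SL_5$ preserves $U$.
Under this group, the vector of weight $\lambda-\alpha_2=\varpi_3-\varpi_2$ generates the module $\Lambda^2K^5$, where $K^5$ has highest weight $\varpi_1$.

The 8-dimensional space $J$ is the sum of the two 4-dimensional subspaces
$$
V_{\{5,4,3\}}(\varpi_5)\subseteq U
\qquad\text{and}\qquad
V_{\{3,4,5\}}(\lambda-\alpha_2)=e_1\wedge K^5.
$$
The restriction of $f$ to $\Lambda^2K^5$ is a degenerate alternating form.
After we apply an element of $SL_5(K)$, its radical contains $e_1$. Then $f$ vanishes on $J$.

For the second statement, consider the subgroup $G_{\{1,\ldots,5\}}$ of the group of type $E_6$.
It has type $D_5$, and $\varpi_2$ restricts to the highest weight of a half-spin representation.
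So $E_6/P_2$ contains a linearly embedded split spinor tenfold.
\end{proof}

\section{Numerical estimates}
Now we can prove Theorem \ref{main}.
The lower bounds are (\ref{lowerbounds}).
By Lemma \ref{charzero}, it suffices to prove the upper bounds for a torsor $\cE$ over a field $F$ of characteristic zero.
For a representation $V$ of $G$, denote by $V_\cE$ its twist by $\cE$. It is an $F$-vector space.
A point of $\cE$ over a field $K$ identifies all twisted objects over $K$ with the split ones.

\begin{proposition}\label{answerseven}
The split simply connected group of type $E_7$ has canonical dimension at most 17.
\end{proposition}
\begin{proof}
The variety $\cE/P_1$ has dimension 33.
The $P_1$-submodule $J\subset V$ defines a subbundle $\mathcal J$ of rank 12 in the trivial bundle with fiber $V_\cE$.
So $\mathcal J^*\oplus\mathcal J^*$ is a bundle of rank 24 generated by its sections from $V_\cE^*\oplus V_\cE^*$.
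Since $F$ is infinite, one of these sections has a zero locus $Z$ of dimension at most $33-24=9$.

By Theorem \ref{pairs}, $Z$ has a point over every field splitting $\cE$.
The derived group of the Levi subgroup of $P_1$ is $\Spin_{12}$.
By Lemmas \ref{levi} and \ref{small}, $\cd(\cE)\le 9+8=17$.
\end{proof}

\begin{proposition}\label{answersix}
The split adjoint group of type $E_6$ has canonical dimension at most 17.
\end{proposition}
\begin{proof}
The weight $\varpi_2$ is the highest root, so $\cE/P_2\subset\PP(V_\cE)$ for the adjoint representation $V$.
This variety has dimension 21. Six general linear forms over $F$ cut out a subvariety $Z$ of dimension 15.
By Proposition \ref{six}, $Z$ has a point over every field splitting $\cE$.

In the simply connected cover, the derived group of the Levi subgroup of $P_2$ is $SL_6$.
It contains the center $\mu_3$, because $\varpi_2$ is trivial on the center.
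So the group $H$ of Lemma \ref{levi} is $SL_6/\mu_3$. By Lemma \ref{small}, $\cd(\cE)\le15+2=17$.
\end{proof}

\begin{theorem}\label{answereight}
The split group of type $E_8$ has canonical dimension at most 63.
\end{theorem}
\begin{proof}
The variety $\cE/P_8\subset\PP(V_\cE)$ has dimension 57.
Eleven general linear forms over $F$ cut out a subvariety $Z$ of dimension 46.
By Theorem \ref{eleven}, $Z$ has a point over every field splitting $\cE$.

The derived group of the Levi subgroup of $P_8$ is simply connected of type $E_7$.
By Lemma \ref{levi} and Proposition \ref{answerseven}, $\cd(\cE)\le46+17=63$.
\end{proof}

\begin{sideremark}\label{gap}
Let $c$ be the largest integer such that all linear sections of codimension $c$ of the split variety $E_8/P_8$ have rational points, over all fields of characteristic zero.
The last proof gives $\cd(E_8)\le74-c$. Together with Theorem \ref{eleven} and (\ref{lowerbounds}), this shows that $11\le c\le14$.
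The equality $c=14$ would imply $\cd(E_8)=60$.
Similarly, $\cd(E_6^{\mathrm{ad}})=16$ would follow if 6 could be replaced with 7 in Proposition \ref{six}.
We do not know whether either of these improvements is possible.
\end{sideremark}

\end{document}
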